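\documentclass[10pt]{article}
\usepackage{amssymb,amsthm,amsmath,enumerate}
\usepackage[left=2cm,right=2cm,top=1.5cm,bottom=1.5cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\Poly}{\mathrm{Poly}}
\newcommand{\mk}{\mathrm{mask}}
\newcommand{\cp}{\mathrm{copy}}

\begin{document}

\title{A doubly exponential lower bound in the removal lemma\\ for arithmetic progressions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The removal lemma for linear systems states that sets containing less than a proportion $\delta$ of the solutions of a system can be made solution-free by deleting a proportion $\varepsilon$ of the group. We show that, for the system of $k$-term arithmetic progressions in $\Z_N$ and every sufficiently large fixed $k$, one must take $\delta\le\exp(-\exp(\varepsilon^{-c}))$. The classical constructions of Behrend and Rankin only force $1/\delta$ to be quasi-polynomial in $1/\varepsilon$. Combined with the theorem of Leng, Sah and Sawhney, our result shows that the constants in the removal lemma are necessarily much worse than those in Szemer\'edi's theorem. It follows from a general representation theorem: any relation among $k$ strings that a small circuit can verify can be enforced by arithmetic progressions, with a loss in density that is polylogarithmic in the length of the strings.
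\end{abstract}

\section{Introduction}

The Triangle Removal Lemma of Ruzsa and Szemer\'edi \cite{RS} implies Roth's theorem on $3$-term arithmetic progressions. Frankl and R\"odl \cite{FR} noticed that a version for hypergraphs would imply Szemer\'edi's theorem in the same way, and such a version was later established \cite{Gow07,NRS,RSk}. These proofs rely on regularity lemmas and give very poor constants. Analytic methods give far better bounds for Szemer\'edi's theorem \cite{Gow01,LSS}, so one may hope that the removal lemmas hold with comparable constants. In this paper we prove that the removal lemma for long arithmetic progressions does not.

\subsection{Arithmetic removal lemmas}

Green \cite{Green} proved a removal lemma for one linear equation in a finite abelian group, and conjectured one for systems of equations in the integers. The conjecture was proved by Shapira \cite{Sha} and by Kr\'al', Serra and Vena \cite{KSV12}. It was extended to integer systems of determinantal $1$ over finite abelian groups in \cite{KSV13}, to the circle by Candela and Sisask \cite{CS}, and to all systems of homomorphisms of finite abelian groups by Vena \cite{Vena}.

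We consider a single system. A \emph{progression} in a finite abelian group $G$ is a tuple $(x_1,\ldots,x_k)\in G^k$ with
\[
x_j-2x_{j+1}+x_{j+2}=0\qquad(1\le j\le k-2).
\]
There are $|G|^2$ progressions, the constant ones included. For this system the results above read as follows.

\begin{theorem}[Removal lemma for progressions \cite{KSV13,Vena}]\label{t.removal}
For every $k\ge3$ and $\varepsilon>0$ there is $\delta>0$ with the following property. If $X_1,\ldots,X_k$ are subsets of a finite abelian group $G$ and $X_1\times\cdots\times X_k$ contains fewer than $\delta|G|^2$ progressions, then all of them can be destroyed by deleting at most $\varepsilon|G|$ elements from each $X_j$.
\end{theorem}

The hypergraph proofs give bounds of Ackermann type for $1/\delta$. For one equation, the work of Fox \cite{Fox} gives a tower of height $O(\log(1/\varepsilon))$. For one equation in $\mathbb F_p^n$, with $p$ fixed, polynomial bounds hold \cite{FL,FLS}. We refer to \cite{CF} for a survey.

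\paragraph{Previous lower bounds.}
The lower bounds that we know of in the literature for cyclic groups come from large solution-free sets; see \cite{RS,Sha,Aar}. One takes all the $X_j$ equal to a periodic extension of such a set. Behrend's sets \cite{Beh} show that $\delta\le\exp(-c\log^2(1/\varepsilon))$ is necessary when $k=3$, and the improvement in \cite{EHPS} changes the constant $c$. Rankin's sets \cite{Ran} give
\[
\delta\le\exp\bigl(-c\,(\log(1/\varepsilon))^{\lceil\log_2k\rceil}\bigr).
\]
For fixed $k$ these bounds are quasi-polynomial. Moreover, any example with $X_1=\cdots=X_k$ is limited by the upper bounds in Szemer\'edi's theorem. Our examples use $k$ different sets.

\subsection{Main notions and results}

\subsubsection{The lower bound}

\begin{theorem}[Doubly exponential lower bound]\label{t.main}
There is $k_0$ such that for every $k\ge k_0$ there is $c=c(k)>0$ for which the following holds. Let $\varepsilon>0$ be sufficiently small, and let $G$ be a finite abelian group whose exponent is sufficiently large in terms of $k$ and $\varepsilon$. Then there are $X_1,\ldots,X_k\subset G$ such that:
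\begin{enumerate}[(i)]
\item $X_1\times\cdots\times X_k$ contains fewer than $\exp(-\exp(\varepsilon^{-c}))\,|G|^2$ progressions;
\item some progression remains whenever at most $\varepsilon|G|$ elements are deleted from each $X_j$.
\end{enumerate}
\end{theorem}

The theorem applies to $\Z_N$ for all large $N$, prime or not. In that case our sets lie in $[0,N/2)$, so it also applies to the integer setting of Green's conjecture.

\subsubsection{Representable relations}

The proofs of Theorem~\ref{t.removal} represent a linear system by hypergraphs. We represent other relations by the linear system.

\begin{definition}[Representation]\label{d.rep}
Let $\mathcal R\subset(\{0,1\}^F)^k$. A \emph{$K$-representation} of $\mathcal R$ in $\Z_M$ consists of sets $X_j\subset\Z_M$ and maps $\pi_j:X_j\to\{0,1\}^F$, for $1\le j\le k$, with the following properties.
\begin{enumerate}[R1]
\item Every progression in $X_1\times\cdots\times X_k$ satisfies $(\pi_1(x_1),\ldots,\pi_k(x_k))\in\mathcal R$.
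\item For each $(o_1,\ldots,o_k)\in\mathcal R$ there is a random progression in $X_1\times\cdots\times X_k$ with $\pi_j(x_j)=o_j$ and
\[
\Pr(x_j=a)\le K\,2^F/M\qquad\text{for all $j$ and all }a\in\Z_M.
\]
\end{enumerate}
\end{definition}

If $\pi_j$ were balanced and defined on the whole group, its fibres would have $M2^{-F}$ elements. Thus $K$ measures the density lost in enforcing $\mathcal R$.

We say that $\mathcal R\subset(\{0,1\}^F)^k$ has \emph{size $F$} if it is recognized by a nondeterministic circuit with at most $F^2$ \textsc{nand} gates. That is, the circuit has auxiliary inputs, and $o\in\mathcal R$ exactly when the output is $1$ for some value of these inputs.

\begin{theorem}[Representation theorem]\label{t.rep}
There is $k_0$ such that for every $k\ge k_0$ there is $C=C(k)$ with the following property. For $F\ge4$, every relation of size $F$ has a $(\log F)^C$-representation in some finite cyclic group.
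\end{theorem}

Theorem~\ref{t.main} needs only the relation $o_1=\cdots=o_k$. The general statement is what allows an induction.

\subsection{Applications}

\paragraph{Removal and Szemer\'edi's theorem.}
Let $\delta_k(\varepsilon)$ be the supremum of the $\delta$ for which Theorem~\ref{t.removal} holds in $\Z_p$ for all sufficiently large primes $p$. Define $\delta_k^{=}(\varepsilon)$ in the same way, but allowing only $X_1=\cdots=X_k$. Let $r_k(N)$ be the largest size of a subset of $\{1,\ldots,N\}$ without non-constant $k$-term progressions. Leng, Sah and Sawhney \cite[Theorem~1.1]{LSS} proved that, for $k\ge5$, there is $c_k>0$ with $r_k(N)=O(N\exp(-(\log\log N)^{c_k}))$.

\begin{corollary}\label{c.sep}
For every sufficiently large $k$ there are $c,C>0$ such that, for all small $\varepsilon$,
\[
\log\log\frac1{\delta_k(\varepsilon)}\ge\varepsilon^{-c}
\qquad\text{and}\qquad
\log\log\frac1{\delta_k^{=}(\varepsilon)}\le\Bigl(\log\frac1\varepsilon\Bigr)^{C}.
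\]
\end{corollary}

\begin{proof}
The first bound is Theorem~\ref{t.main}. For the second we use the averaging argument of Varnavides \cite{Var}. By \cite{LSS} there is $n\le\exp\exp((\log(1/\varepsilon))^{O(1)})$ with $r_k(n)<\varepsilon n/2$. Let $p>n$ be prime and $X\subset\Z_p$. If $|X|\le\varepsilon p$ we may delete all of $X$. Otherwise, for uniform $x,d\in\Z_p$, the set $\{1\le i\le n:x+id\in X\}$ has at least $\varepsilon n/2$ elements with probability at least $\varepsilon/2$. In that case it contains a non-constant progression. Each of the at most $n^2$ such progressions is sent to a uniform progression of $\Z_p$. So $X^k$ contains at least $\varepsilon p^2/(2n^2)$ progressions.
\end{proof}

The preprint \cite{OAI} announces quasi-polynomial bounds in Szemer\'edi's theorem, which would widen this gap further. We do not use it.

The usual deduction of Szemer\'edi's theorem from Theorem~\ref{t.removal} requires $\delta>1/N$. By Theorem~\ref{t.main}, no improvement of the constants can make this deduction give a density bound better than a fixed power of $1/\log\log N$ when $k$ is large. This is the shape of the bound of Gowers \cite{Gow01}.

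\subsection{Outline of the paper}

Section~\ref{s.rep} deduces Theorem~\ref{t.main} from Theorem~\ref{t.rep}. The rest of the paper shows how to pass from relations of size $\sqrt F$ to relations of size $F$ while losing only a constant factor. Doing this $O(\log\log F)$ times proves Theorem~\ref{t.rep}.

We think of each position $j$ as seeing its own term of a progression, together with a short \emph{message}. The messages are supplied by the smaller representation, which guarantees that they satisfy a relation of our choice.

The main new ingredient is in Section~\ref{s.locate}. There we confine $b$ polynomial sequences on the circle to arcs of length $2/b$, and the loss does not depend on $b$. Restricting each coordinate directly to an arc, as in the classical constructions, loses a factor exponential in $b$. Section~\ref{s.zero} combines this with sums of squares to test an identity that is much longer than the messages. Section~\ref{s.induction} encodes a circuit by a bounded number of such identities.

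Several ideas are borrowed. The digit expansions and sums of squares in Section~\ref{s.zero} are those of Behrend \cite{Beh} and Rankin \cite{Ran}. The view of such constructions as protocols goes back to Chandra, Furst and Lipton \cite{CFL}. Hiding values in the coefficients of polynomials, and computing with them, comes from \cite{Shamir,BGW}; see also \cite{IKOS}. The masks in Section~\ref{s.locate} are used as in private information retrieval \cite{CGKS}, and the sequence of sparse checks of decreasing sizes resembles Spielman's codes \cite{Spi}.

\section{Representable relations and the removal lemma}\label{s.rep}

\subsection{Notation}

Logarithms are in base $2$ and $[h]=\{1,\ldots,h\}$. We write $\T=\mathbb R/\Z$ and $\|x\|$ for the distance from $x$ to $\Z$. For vectors, $\|x\|$ is the maximum over the coordinates. A random element of a finite set $\Omega$ is \emph{$K$-spread} if it takes each value with probability at most $K/|\Omega|$.

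Let $A$ be an abelian group and $\partial x(j)=x(j+1)-x(j)$. We denote by $\Poly_D(A)$ the set of sequences $x:\Z\to A$ with $\partial^{D+1}x=0$. Such a sequence has the form $x(j)=\sum_{i\le D}\binom ji\partial^ix(0)$. We call the $\partial^ix(0)$ its \emph{coefficients}. Sequences given on $[h]$ whose $(D+1)$-th differences vanish there are identified with their extensions to $\Z$. If $A$ is a commutative ring and $x\in\Poly_D(A)$, then
\begin{equation}\label{e.square}
x^2\in\Poly_{2D}(A),\qquad\partial^{2D}(x^2)=\binom{2D}D(\partial^Dx)^2.
\end{equation}
Given $D$ and $h$, put $\Lambda=(2h)^{D+1}$. The expansion above, centred at a suitable point, gives two facts about $x\in\Poly_D(\T)$.
\begin{enumerate}[(F1)]
\item If $\|x(j)\|\le\tau$ at $D+1$ consecutive points of $[h]$, then $\|x(j)\|\le\Lambda\tau$ for all $j\in[h]$.
\item Changing each coefficient by at most $\tau$ changes each value on $[h]$ by at most $\Lambda\tau$.
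\end{enumerate}

\subsection{From representations to the lower bound}

\begin{proof}[Proof of Theorem~\ref{t.main} from Theorem~\ref{t.rep}]
For large $F$ the relation $o_1=\cdots=o_k$ has size $F$. Take a $K$-representation of it in $\Z_M$, with $K=(\log F)^C$. Let $O$ be the set of strings whose fibres under $\pi_1$ and under $\pi_2$ both have at most $4M2^{-F}$ elements. Then $|O|\ge2^{F-1}$. Put $Y_j=\pi_j^{-1}(O)$.

A progression is determined by its first two terms. By R1, the product $\prod_jY_j$ therefore contains at most $16\cdot2^{-F}M^2$ progressions. Choosing $o\in O$ uniformly and applying R2, we obtain a random progression in $\prod_jY_j$ whose terms are $2K$-spread in $\Z_M$.

Let $N\ge4(k+1)M$. Let $A_j\subset\Z_N$ consist of the integers in $[0,N/2)$ whose residue modulo $M$ is in $Y_j$. A progression of $\Z_N$ with all its terms in $[0,N/2)$ is a progression of integers. Each residue modulo $M$ has at most $N/M$ lifts to this interval. Hence $\prod_jA_j$ contains at most $16\cdot2^{-F}N^2$ progressions.

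Write our random progression as $a+(j-1)d \bmod M$, with $0\le a,d<M$. Choose $u$ uniformly in $\{0,\ldots,U-1\}$, where $U=\lfloor N/(2M)\rfloor-k\ge N/(4M)$. The integers $a+(j-1)d+Mu$ form a progression in $\prod_jA_j$ whose terms are $8K$-spread in $\Z_N$.

A group $G$ of exponent $N$ maps homomorphically onto $\Z_N$. Let $X_j$ be the preimage of $A_j$. The proportion of progressions is unchanged. Lifting the random progression and adding a uniform element of the kernel to all its terms keeps them $8K$-spread. So deleting at most $\varepsilon|G|$ elements from each $X_j$ destroys the random progression with probability at most $8kK\varepsilon$.

Take $F=\lfloor2^{(9k\varepsilon)^{-1/C}}\rfloor$. Then $8kK\varepsilon<1$, which gives (ii). For any fixed $c<1/C$ and small $\varepsilon$ we have $16\cdot2^{-F}<\exp(-\exp(\varepsilon^{-c}))$, which gives (i).
\end{proof}

\section{Locating a polynomial sequence}\label{s.locate}

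Fix $D\ge1$ and put
\[
\theta=\frac1{100(D+1)},\qquad\eta=\frac{\theta^2}{10}.
\]
Implied constants in this section depend only on $D$. A sequence $t\in\Poly_D(\T)$ is \emph{good} if $\|t(j)\|\le\eta$ for all $j\in[h]$, where $h$ is chosen in the next lemma.

\subsection{Two families of linear forms}

Given vectors $a_{j,l}\in\Z^d$, for $j\in[h]$ and $l\in[s]$, we consider the following condition on $t\in\Poly_D(\T^d)$:
\begin{equation}\label{e.cos}
\frac1{hs}\sum_{j\in[h]}\sum_{l\in[s]}\cos\bigl(2\pi\,a_{j,l}\cdot t(j)\bigr)\ge1-3\theta.
\end{equation}

\begin{lemma}\label{l.rows}
There are $h\ge2D+2$ and $W$, depending only on $D$, for which the following hold.
\begin{enumerate}[(a)]
\item For $d\ge1$ and $s\ge\theta d/2$ there are $a_{j,l}\in\Z_{\ge0}^d$ of $\ell_1$-norm at most $W$ such that \eqref{e.cos} implies that all but at most $\eta d$ coordinates of $t$ are good.
\item For large $b$ and $s\ge\theta b^2$ there are $a_{j,l}\in\Z_{\ge0}^b$ of $\ell_1$-norm at most $\Lambda b^2$ such that \eqref{e.cos} implies $\|t(j)\|\le1/b$ for all $j\in[h]$.
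\end{enumerate}
\end{lemma}

\begin{proof}
We take $h$ to be a multiple of $D+1$, and split $[h]$ into \emph{blocks} of $D+1$ consecutive integers.

Let $a$ be a random vector in $\Z^d$ of $\ell_1$-norm at most $V$, and let $\varphi(v)=\E\cos(2\pi\,a\cdot v)$. Take the $a_{j,l}$ to be independent copies of $a$. For fixed $t$, Hoeffding's inequality shows that the left side of \eqref{e.cos} exceeds $\frac1h\sum_j\varphi(t(j))$ by more than $\theta$ with probability at most $\exp(-hs\theta^2/2)$.

Put $Q=\lceil100\Lambda V/\theta\rceil$. By (F2), rounding the coefficients of $t$ to multiples of $1/Q$ changes each cosine by at most $\theta/10$. There are $Q^{(D+1)d}$ rounded sequences. So, provided that
\begin{equation}\label{e.union}
hs\theta^2/2>(D+1)\,d\,\log Q,
\end{equation}
we can fix the $a_{j,l}$ so that, for every $t$, the left side of \eqref{e.cos} is at most $\frac1h\sum_j\varphi(t(j))+2\theta$. If each block contains some $j$ with $\varphi(t(j))\le1/2$, this bound is at most $1-48\theta$, and \eqref{e.cos} fails.

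We use the following estimate in both parts. If $u$ is uniform in $[R]$ and $\|v\|\ge1/R$, then $|\E e^{2\pi iuv}|\le1/(2R\|v\|)\le1/2$.

For (a), let $R=\lceil\Lambda/\eta\rceil$ and $w=\lceil2(D+1)/\eta\rceil$. Let $a$ be a sum of $w$ independent vectors, each a uniformly chosen standard basis vector multiplied by a uniform element of $[R]$. Thus $V=W=wR$ and $\log Q=O(\log h)$. Condition \eqref{e.union} holds for all $d$ and $s\ge\theta d/2$ once $h$ is large, and we fix such an $h$.

Suppose that more than $\eta d$ coordinates of $t$ are not good. By (F1), each of them has norm greater than $\eta/\Lambda$ somewhere in each block. So each block contains a $j$ at which at least $\eta d/(D+1)$ coordinates have norm greater than $\eta/\Lambda$. For this $j$,
\[
\varphi(t(j))\le\Bigl(1-\frac\eta{2(D+1)}\Bigr)^w\le\frac12.
\]
Hence \eqref{e.cos} fails.

For (b), let $d=b$ and let $a$ be uniform in $[\Lambda b]^b$. Now $\log Q=O(\log b)$, so \eqref{e.union} holds for large $b$. If $\|t(j)\|>1/b$ for some $j\in[h]$, then by (F1) each block contains a $j'$ with $\|t(j')\|>1/(\Lambda b)$. For this $j'$ we have $\varphi(t(j'))\le1/2$, and again \eqref{e.cos} fails.
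\end{proof}

\subsection{The messages and the tests}

From now on $b$ is a large power of $2$ and $\Gamma=2^{-b}\Z/\Z\subset\T$. Multiples of $2^{-b}$ are stored as integers, and polynomial sequences are stored by their coefficients.

We call a set of tuples \emph{short} if its tuples consist of $O(b^3)$ integers of $O(b)$ bits, each in a prescribed interval, and the set is recognized by a nondeterministic circuit with $O(b^8)$ gates. The message sets $\Omega_j$ below are products of such intervals. A \emph{test} on a set is simply a subset of it, whose elements are said to \emph{pass}. Tests need not be efficiently computable.

\begin{proposition}[Locating a sequence]\label{p.locate}
There is $K=K(D)$ such that, for every large power of two $b$, the following exist:
\begin{itemize}
\item finite sets $\Omega_1,\ldots,\Omega_h$;
\item a short set $\mathcal P\subset\Poly_D(\Gamma^b)\times\prod_j\Omega_j$;
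\item a test on $\Omega_j\times\T^b$ for each $j\in[h]$.
\end{itemize}
They have the following properties, where $x$ denotes any element of $\Poly_D(\T^b)$.
\begin{enumerate}[P1]
\item For each $\hat x\in\Poly_D(\Gamma^b)$ there is a random $\omega$ with $(\hat x,\omega)\in\mathcal P$ such that each $\omega_j$ is $K$-spread.
\item If $(\hat x,\omega)\in\mathcal P$ and $\|x(j)-\hat x(j)\|\le2^{-b/2}$ for all $j\in[h]$, then every $(\omega_j,x(j))$ passes.
\item If $(\hat x,\omega)\in\mathcal P$ and every $(\omega_j,x(j))$ passes, then $\|x(j)-\hat x(j)\|\le1/b$ for all $j\in[h]$.
\end{enumerate}
\end{proposition}

The idea is as follows. A position receives a list of affine forms and checks that about the expected number of them land in a short arc. A random point passes this check with high probability. Most of the forms are ones that we already control, and we arrange that they miss the arc. The remaining forms are then forced to hit it, so we gain control over them too. The position cannot tell the two kinds apart. The same controlled forms serve all $h$ positions, which is why the number of controlled forms can double at each stage.

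\begin{proof}
\emph{Parameters.} Choose a power of two $m_*$, depending only on $D$, such that
\[
\sum_{i\ge0}2h\exp(-\eta^22^im_*/2)\le\tfrac12.
\]
Put $m_0=b$ and $m_i=b^2/2^{i-1}$ for $1\le i\le L$, where $L$ is defined by $m_L=m_*$. Put $s_i=\lceil(2\theta-\eta)m_i\rceil\ge\theta m_i$ and $B_i=b^{7i}$, and let $Q=\lceil4\Lambda/\eta\rceil$.

For $i\in[L]$ fix vectors $a_{i,j,l}\in\Z_{\ge0}^{m_{i-1}}$, with $j\in[h]$ and $l\in[s_i]$. We take them from Lemma~\ref{l.rows}(b) when $i=1$, and from Lemma~\ref{l.rows}(a) when $i\ge2$. They all have $\ell_1$-norm at most $b^3$.

Call $u\in\Gamma^{m_i}$ \emph{balanced} if
\[
|\{r:\|u_r\|\le\theta\}|\ge s_i\qquad\text{and}\qquad|\{r:\|u_r\|\le\theta+2\eta\}|\le s_i+6\eta m_i.
\]
For a uniform $u$, the two counts have means $(2\theta+o(1))m_i$ and $(2\theta+4\eta+o(1))m_i$ as $b\to\infty$. By Hoeffding's inequality, $u$ fails to be balanced with probability at most $2\exp(-\eta^2m_i/2)$.

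\emph{The messages.} We let $\mathcal P$ consist of all pairs $(\hat x,\omega)$ that can be obtained as follows. Choose
\begin{itemize}
\item \emph{masks} $\mu_{i,r}\in[B_i]^b$, for $i\in[L]$ and $r\in[m_i]$;
\item balanced vectors $u_{i,j}\in\Gamma^{m_i}$, for $i\in[L]$ and $j\in[h]$;
\item vectors $\nu'_r\in[B_{L+1}]^b$, for $r\in[m_L]$.
\end{itemize}
Let $\mu_{0,1},\ldots,\mu_{0,b}$ be the standard basis of $\Z^b$. Define
\[
\rho_{i,j,l}=\sum_{r\in[m_{i-1}]}(a_{i,j,l})_r\,\mu_{i-1,r}\in\Z^b.
\]
For given $i$ and $j$, call the first $s_i$ indices $r$ with $\|u_{i,j,r}\|\le\theta$ \emph{loaded}. Put
\[
v_{i,j,r}=\begin{cases}\mu_{i,r}+\rho_{i,j,l}&\text{if $r$ is the $l$-th loaded index,}\\ \mu_{i,r}&\text{if $r$ is not loaded,}\end{cases}
\qquad c_{i,j,r}=u_{i,j,r}-v_{i,j,r}\cdot\hat x(j)\in\Gamma.
\]
The message $\omega_j$ contains the pairs $(v_{i,j,r},c_{i,j,r})$ for all $i$ and $r$.

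In addition, positions $1,\ldots,D+1$ receive all the vectors $\nu_r=\nu'_r+\mu_{L,r}$, and positions $D+2,\ldots,2D+2$ receive all the $\nu'_r$. With each such vector $\nu$, position $j$ also receives an element $g\in Q^{-1}\Z/\Z$ nearest to $\nu\cdot\hat x(j)$.

The entries of $\rho_{i,j,l}$ lie between $0$ and $b^3B_{i-1}=b^{-4}B_i$. In $\Omega_j$ we therefore let the entries of $v_{i,j,r}$ range over $[(1+b^{-4})B_i]$, and those of $\nu_r$ or $\nu'_r$ over $[(1+b^{-4})B_{L+1}]$. The elements $c$ and $g$ range over their whole groups.

Since $L=O(\log b)$, all these vectors have $\ell_1$-norm at most $2^{b/4}$. The messages are computed from $\hat x$ and the choices, and the choices are checked, by $O(b^5)$ arithmetic operations and comparisons on integers of $O(b)$ bits. So $\mathcal P$ is short.

\emph{The tests.} The pair $(\omega_j,x(j))$ passes if both of the following hold.
\begin{enumerate}[(T1)]
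\item For each $i\in[L]$, at least $s_i$ indices $r$ satisfy $\|v_{i,j,r}\cdot x(j)+c_{i,j,r}\|\le\theta+\eta$.
\item Each pair $(\nu,g)$ in $\omega_j$ satisfies $\|\nu\cdot x(j)-g\|\le1/Q$.
\end{enumerate}

\emph{Proof of P1.} Make all the choices independently and uniformly. By the choice of $m_*$, independent uniform vectors $u_{i,j}$ are all balanced with probability at least $1/2$. So the probability of any given value of $(u_{i,j})_{i\in[L]}$ is at most $2\prod_i|\Gamma|^{-m_i}$.

Fix $j$. Given $\hat x$, the message $\omega_j$ determines the vectors $u_{i,j}$, and hence the loaded indices. It then determines the masks, one stage at a time: the masks of stage $i-1$ give the $\rho_{i,j,l}$, and subtracting these from the loaded $v_{i,j,r}$ gives the masks of stage $i$. If $j\le2D+2$, it also determines the $\nu'_r$.

The masks and the $\nu'_r$ have at most $3b^3$ entries in all. Comparing the ranges of the choices with those of the message, we get
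\[
|\Omega_j|\Pr(\omega_j=\omega)\le2\,(1+b^{-4})^{3b^3}Q^{m_*}\le4Q^{m_*}\qquad\text{for all }\omega\in\Omega_j.
\]

\emph{Proof of P2.} Let $t=x-\hat x$. Then
\begin{equation}\label{e.shift}
v_{i,j,r}\cdot x(j)+c_{i,j,r}=u_{i,j,r}+v_{i,j,r}\cdot t(j).
\end{equation}
Each vector in the message has inner product of norm at most $2^{-b/4}$ with $t(j)$. So the loaded indices satisfy the inequality in (T1), and (T2) holds as well.

\emph{Proof of P3.} Again let $t=x-\hat x\in\Poly_D(\T^b)$. Call a mask $\mu$ good if the sequence $\mu\cdot t$ is good. We show by downward induction on $i\in[L]$ that all but at most $\eta m_i$ masks of stage $i$ are good.

By (T2), each of $\nu_r\cdot t$ and $\nu'_r\cdot t$ has norm at most $2/Q$ at $D+1$ consecutive points. By (F1), their difference has norm at most $4\Lambda/Q\le\eta$ on $[h]$. So all masks of stage $L$ are good.

Assume the claim for stage $i$, and fix $j$. At least $s_i$ indices satisfy the inequality in (T1). Discard those whose mask is not good; there are at most $\eta m_i$ of them. If a remaining index $r$ is not loaded, then \eqref{e.shift} gives $\|u_{i,j,r}\|\le\theta+2\eta$. The $s_i$ loaded indices also satisfy this bound, so balance allows at most $6\eta m_i$ such unloaded indices. Thus at least $s_i-7\eta m_i$ of the remaining indices are loaded.

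If the $l$-th loaded index remains, then \eqref{e.shift} gives
\[
\|\rho_{i,j,l}\cdot t(j)\|\le(\theta+\eta)+\theta+\eta\le3\theta.
\]
Since $7\eta m_i/s_i\le7\eta/\theta$ and $\theta\le1/200$, it follows that
\[
\frac1{s_i}\sum_{l\in[s_i]}\cos\bigl(2\pi\,\rho_{i,j,l}\cdot t(j)\bigr)\ge1-18\pi^2\theta^2-\frac{14\eta}\theta\ge1-3\theta.
\]
Now $\rho_{i,j,l}\cdot t(j)=a_{i,j,l}\cdot t'(j)$, where $t'=(\mu_{i-1,r}\cdot t)_{r\in[m_{i-1}]}$. Averaging over $j$, we see that $t'$ satisfies \eqref{e.cos}. If $i\ge2$, Lemma~\ref{l.rows}(a) gives the claim for stage $i-1$. If $i=1$, then $t'=t$, and Lemma~\ref{l.rows}(b) gives P3.
\end{proof}

\section{Testing a second difference}\label{s.zero}

From now on $D=2^{101}$, and $h$ and $\Lambda$ are the corresponding absolute constants.

\begin{proposition}[Testing a second difference]\label{p.zero}
There is an absolute constant $K_0$ with the following property. Let $b$ be a large power of two and let $M\ge2$ satisfy $\log M\le b^{100}$. Then there are finite sets $\Omega_1,\ldots,\Omega_h$, a short set $\mathcal Z\subset\prod_j\Omega_j$, and tests on the sets $\Omega_j\times\Z_M$, such that the following hold for every $z\in\Poly_2(\Z_M)$.
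\begin{enumerate}[Z1]
\item If $\partial^2z=0$, there is a random $\omega\in\mathcal Z$ such that each $\omega_j$ is $K_0$-spread and every $(\omega_j,z(j))$ passes.
\item If $\omega\in\mathcal Z$ and every $(\omega_j,z(j))$ passes, then $\partial^2z=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
There are rounds $e=0,\ldots,100$, and the message of a position is the concatenation of its messages in all rounds. Put $D_e=2^{e+1}$, $M_0=M$ and $z_0=z$. At the start of round $e$, position $j$ has computed a value $z_e(j)\in\Z_{M_e}$. The moduli are defined by
\[
B_e=\lceil M_e^{1/(b-1)}\rceil,\qquad M_{e+1}=B_e^2\,b^5.
\]
Since $\log M_{e+1}\le(3/b)\log M_e+6\log b$, we have $\log M_{100}\le3^{100}+12\log b\le b$.

\emph{A round with $e<100$.} Position $j$ forms the point $x(j)\in\T^b$ with coordinates
\[
x_c(j)=B_e^{\,c}\,z_e(j)/M_e\qquad(0\le c\le b-1).
\]
The admissible messages of the round are built as follows.
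\begin{itemize}
\item Choose $(\hat x,\omega')\in\mathcal P$ with $\hat x\in\Poly_{D_e-1}(\Gamma^b)$, where $\mathcal P$ comes from Proposition~\ref{p.locate}.
\item For each $c$, lift the coefficients of $\hat x_c$ to $[0,1)$ and add a constant $g_c\in\{0,\ldots,b-1\}$. This gives a real polynomial $f_c$ of degree less than $D_e$ which reduces to $\hat x_c$ modulo $1$.
\item For each $c$ and $j$, choose $\xi_{c,j}\in2^{-b}\Z$ with $|\xi_{c,j}|<\frac12-\frac1b$, and put $w_{c,j}=f_c(j)+\xi_{c,j}$.
\end{itemize}
Position $j$ receives $\omega'_j$ and the numbers $w_{c,j}$, whose prescribed range is $2^{-b}\Z\cap[-1,b+\Lambda+1]$. It applies the test of Proposition~\ref{p.locate} to $(\omega'_j,x(j))$. It then takes the representative $\tilde x_c(j)$ of $x_c(j)$ in $[w_{c,j}-\frac12,w_{c,j}+\frac12)$ and computes the integers
\[
d_c(j)=B_e\tilde x_c(j)-\tilde x_{c+1}(j)\quad(0\le c\le b-2),\qquad z'(j)=\sum_cd_c(j)^2.
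\]
Finally it sets $z_{e+1}(j)=z'(j)\bmod M_{e+1}$.

We claim that if $z_e\in\Poly_{D_e}(\Z_{M_e})$, the messages are admissible and all the tests of the round pass, then
\begin{equation}\label{e.round}
z_{e+1}\in\Poly_{D_{e+1}}(\Z_{M_{e+1}}),\qquad\text{and}\qquad\partial^{D_{e+1}}z_{e+1}=0\iff\partial^{D_e}z_e=0.
\end{equation}
By P3 and the bound on $\xi_{c,j}$, we have $|\tilde x_c(j)-f_c(j)|\le1/b$ on $[h]$. The differences $\partial^{D_e+1}\tilde x_c$ are integers, because $x_c\in\Poly_{D_e}(\T)$. Their absolute values are at most $2^{D_e+1}/b<1$, so they vanish. Thus $\tilde x_c$ is a real polynomial of degree at most $D_e$. The constant $\lambda_c=\partial^{D_e}\tilde x_c$ satisfies $|\lambda_c|\le2^{D_e}/b<1$.

It follows that $d_c\in\Poly_{D_e}(\Z)$. By \eqref{e.square}, $z'\in\Poly_{D_{e+1}}(\Z)$ and
\[
\partial^{D_{e+1}}z'=\binom{2D_e}{D_e}\sum_c(B_e\lambda_c-\lambda_{c+1})^2.
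\]
On $[h]$ we have $|d_c|\le4B_eb$. So this non-negative integer is at most $2^{D_{e+1}}\cdot16B_e^2b^3<M_{e+1}$. Hence $\partial^{D_{e+1}}z_{e+1}=0$ if and only if $\lambda_{c+1}=B_e\lambda_c$ for all $c$.

If these equalities hold, then $M_e|\lambda_0|\le B_e^{b-1}|\lambda_0|=|\lambda_{b-1}|<1$. But $M_e\lambda_0$ is an integer congruent to $\partial^{D_e}z_e$ modulo $M_e$, so $\partial^{D_e}z_e=0$. Conversely, if $\partial^{D_e}z_e=0$, then each $\lambda_c$ is an integer, hence zero. This proves \eqref{e.round}.

\emph{The last round.} Position $j$ forms $x_c(j)=2^cz_{100}(j)/M_{100}$ for $0\le c\le b-1$. It receives only $\omega'_j$, where $(\hat x,\omega')\in\mathcal P$ and $\hat x\in\Poly_{D-1}(\Gamma^b)$, and it applies the test of Proposition~\ref{p.locate}.

Let $\mathcal Z$ be the set of tuples of messages that are admissible in every round. It is short.

\emph{Proof of Z2.} By \eqref{e.round}, $z_{100}\in\Poly_D(\Z_{M_{100}})$. Put $\lambda=\partial^Dz_{100}/M_{100}\in\T$. By P3, $\|2^c\lambda\|\le2^D/b<1/4$ for $0\le c\le b-1$. Hence $2^{b-1}\|\lambda\|=\|2^{b-1}\lambda\|<1/4$. As $M_{100}\le2^b$, this forces $\lambda=0$. Applying \eqref{e.round} backwards gives $\partial^2z=0$.

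\emph{Proof of Z1.} We generate the rounds in order, maintaining $\partial^{D_e}z_e=0$. In round $e$ the sequence $x$ then has degree less than $D_e$. Let $\hat x$ be obtained by rounding its coefficients to $\Gamma$, and choose $\omega'$ by P1. By (F2) and P2 the tests pass.

For $e<100$, choose the $g_c$ and $\xi_{c,j}$ independently and uniformly. The invariant persists by \eqref{e.round}. Given $f_c-g_c$, the number $w_{c,j}$ determines both $g_c$ and $\xi_{c,j}$. So it takes each value with probability at most $1/(2^b(b-3))$, while its range has at most $2^b(b+\Lambda+3)$ elements. Therefore $(w_{c,j})_c$ is spread with constant
\[
\Bigl(\frac{b+\Lambda+3}{b-3}\Bigr)^b=O(1).
\]
Conditionally on the earlier rounds, the message of position $j$ in each round is thus $O(1)$-spread. The same holds for the concatenation of the $101$ messages.
\end{proof}

\section{Proof of Theorem~\ref{t.rep}}\label{s.induction}

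Let $k\ge k_0=16h^2$. Constants may now depend on $k$. Let $\mathcal H(F,K)$ be the statement that every relation of size $F$ has a $K$-representation in a cyclic group whose order has no prime factor larger than $2F^4$.

\begin{proposition}[Inductive step]\label{p.step}
There are $F_0$ and $K_1$, depending only on $k$, such that for $F\ge F_0$ the statement $\mathcal H(\lfloor\sqrt F\rfloor,K)$ implies $\mathcal H(F,K_1K)$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{t.rep} from Proposition~\ref{p.step}]
Suppose first that $F<F_0$. List $\mathcal R$ as $o^{(1)},\ldots,o^{(n)}$ and work modulo $2^{2n+3}$. Put $X_j=\{3^1,\ldots,3^n\}$ and $\pi_j(3^i)=o_j^{(i)}$. Every progression in $\prod_jX_j$ is constant, so this is a $2^{2n+3}$-representation. Since $n\le2^{kF_0}$, the loss is bounded in terms of $k$.

Any $F\ge4$ is brought below $F_0$ by at most $1+\log\log F$ square roots. Proposition~\ref{p.step} then gives a loss of $O(K_1^{1+\log\log F})\le(\log F)^C$.
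\end{proof}

In the rest of the section we prove Proposition~\ref{p.step}. Let $\mathcal R$ have size $F$, with $F$ large, and put $F'=\lfloor\sqrt F\rfloor$.

\subsection{From the circuit to linear equations}

Fix primes $q_1<q_2$ in $[\sqrt k,4\sqrt k]$. They have two properties that we need. Each residue class modulo $q_1$ or $q_2$ has at least $h$ elements in $[k]$. Two distinct elements of $[k]$ cannot be congruent modulo both primes.

We introduce variables $\beta_t\in\{0,1\}$, indexed by \emph{cells} $t\in[n]$. For each triple
\[
\sigma=(i,q,s),\qquad i\in[k],\quad q\in\{q_1,q_2\},\quad0\le s<F,
\]
there is a \emph{mask block} and a \emph{copy block}, each of $\lceil\log q_2\rceil$ cells. All these blocks are disjoint. If $(u_t)_{t\in[n]}$ is a family of integers and the mask block of $\sigma$ is $t_0,t_1,\ldots$, we write $u^\mk_\sigma=\sum_a2^au_{t_a}$. We define $u^\cp_\sigma$ in the same way from the copy block.

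Consider the circuit that reads the copy blocks, computes
\begin{equation}\label{e.decode}
R_{i,q}=\sum_{s<F}\beta^\cp_{(i,q,s)}\,q^s,\qquad o_i=(R_{i,q_1}+R_{i,q_2})\bmod2^F,
\end{equation}
and runs the nondeterministic circuit of $\mathcal R$ on $(o_1,\ldots,o_k)$. Here strings are identified with integers in $[0,2^F)$. This circuit has $O(F^2)$ gates.

Add one cell for each auxiliary input and two cells for each gate. For bits $a,a',c$, we have $c=\textsc{nand}(a,a')$ if and only if $a+a'+2c-d=2$ for some bit $d$. We impose one such equation for each gate, and one more equation saying that the output is $1$.

We obtain $n\le F^3$ cells and a system of $O(F^2)$ linear equations $E(\beta)=c_E$, with bounded integer coefficients. The mask blocks do not appear in it. An assignment to the copy blocks extends to a solution in bits if and only if \eqref{e.decode} gives an element of $\mathcal R$.

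\subsection{Construction of the representation}

Choose distinct primes $p_1,\ldots,p_n$ in $(F^4,2F^4]$ and let $M=\prod_tp_t$. Then $F^4<M$ and $\log M\le F^4$.

Suppose that position $j$ holds $y(j)\in\Z_M$. Let $y_t(j)\in\{0,\ldots,p_t-1\}$ be its residue modulo $p_t$. For $\sigma=(i,q,s)$, let $\rho_\sigma(j)\in\{0,\ldots,q-1\}$ be the residue of $y^\mk_\sigma(j)$ modulo $q$. The string attached to $y(j)$ is
\begin{equation}\label{e.pi}
\Bigl(\sum_{q\in\{q_1,q_2\}}\sum_{s<F}\rho_{(j,q,s)}(j)\,q^s\Bigr)\bmod2^F.
\end{equation}

We apply Proposition~\ref{p.zero} to $2k+2$ sequences with values in $\Z_M$, taking $b$ to be the least power of two with $b\ge F^{1/25}$. Each sequence is tested on $h$ equally spaced positions, renumbered as $1,\ldots,h$. In each case position $j$ can compute the $j$-th value from $y(j)$ alone.

\begin{center}
\renewcommand{\arraystretch}{1.5}
\begin{tabular}{|l|l|l|}
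\hline
\textbf{Sequence}&\textbf{Positions}&\textbf{Purpose}\\ \hline
$z^{\mathrm{bit}}(j)=y(j)^2-j\,y(j)$&$1,\ldots,h$&the $\beta_t$ are bits\\ \hline
$z^{\mathrm{eq}}(j)=\sum_E\bigl(E((y_t(j))_t)-c_E\,j\bigr)^2$&$1,\ldots,h$&the equations hold\\ \hline
$z^{i,q}(j)=\sum_{\sigma=(i,q,s)}\bigl(y^\cp_\sigma(j)-j\,\rho_\sigma(j)\bigr)^2$&the first $h$ with $j\equiv i\pmod q$&the copies are correct\\ \hline
\end{tabular}
\end{center}
The last row gives one sequence for each pair $(i,q)$, with the sum taken over $s$.

The messages received by position $j$ range over a product $\Omega_j^*$ of intervals. Number its elements in mixed radix, using $\lceil\log|\Omega_j^*|\rceil=O(b^4)\le F'$ bits. Let $\mathcal R'\subset(\{0,1\}^{F'})^k$ consist of the tuples of strings whose initial segments encode messages lying in all $2k+2$ sets $\mathcal Z$. The remaining bits are arbitrary. The mixed radix encoding can be verified with $O(b^8)$ gates, and the sets $\mathcal Z$ are short. Since $O(b^8)\le F'^2$, the relation $\mathcal R'$ has size $F'$.

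By hypothesis, $\mathcal R'$ has a $K$-representation $(X'_j,\pi'_j)$ in a group $\Z_{M'}$. The prime factors of $M'$ are at most $2F'^4<F^4$. So $\Z_M\times\Z_{M'}$ is cyclic, and its order has no prime factor larger than $2F^4$.

Let $X_j$ be the set of pairs $(y(j),x'_j)\in\Z_M\times X'_j$ such that:
\begin{itemize}
\item $y_t(j)\ne p_t-1$ for all $t$;
\item $\pi'_j(x'_j)$ begins with the code of an element of $\Omega_j^*$, and with these messages position $j$ passes all its tests.
\end{itemize}
Let $\pi_j(y(j),x'_j)$ be the string \eqref{e.pi}.

\subsection{Property R1}

Take a progression $(y(j),x'_j)_{j\in[k]}$ in $\prod_jX_j$. By R1 for $\mathcal R'$, the messages of each of the $2k+2$ tests lie in $\mathcal Z$. So Z2 applies to each sequence once we know that it has degree at most $2$.

The sequence $y$ is in $\Poly_1(\Z_M)$. Let $\beta=\partial y$. Then $z^{\mathrm{bit}}$ has degree at most $2$, with second difference $2(\beta^2-\beta)$. By Z2, the residue $\beta_t$ of $\beta$ modulo $p_t$ is $0$ or $1$. Since $y_t(j)\ne p_t-1$ for all $j$, there are integers $\alpha_t$ such that
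\[
y_t(j)=\alpha_t+j\beta_t\quad\text{in }\Z,\qquad\text{for all }j\in[k].
\]

Consequently $z^{\mathrm{eq}}$ has degree at most $2$. Its second difference is $2\sum_E(E(\beta)-c_E)^2$, where $\beta$ now denotes the vector of bits. This integer is $O(F^2)$, hence smaller than $M$. By Z2 it is zero, so the bits solve the system.

For $\sigma=(i,q,s)$, the value $\rho_\sigma(j)$ is the same for all $j\equiv i\pmod q$. On this class, $z^{i,q}$ therefore has degree at most $2$, with second difference
\[
2q^2\sum_{\sigma=(i,q,s)}\bigl(\beta^\cp_\sigma-\rho_\sigma(i)\bigr)^2=O(F)<M.
\]
By Z2 we get $\beta^\cp_\sigma=\rho_\sigma(i)$ for all $\sigma=(i,q,s)$. So the strings \eqref{e.pi} coincide with the strings \eqref{e.decode}. These form an element of $\mathcal R$, because the bits solve the system.

\subsection{Property R2}

Fix $o\in\mathcal R$. We generate a progression in four steps.

\begin{enumerate}
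\item Independently for each $i$, choose $(R_{i,q_1},R_{i,q_2})$ uniformly among the pairs of integers with $0\le R_{i,q}<q^F$ whose sum is congruent to $o_i$ modulo $2^F$. For $\sigma=(i,q,s)$, let $r_\sigma$ be the $s$-th digit of $R_{i,q}$ in base $q$.
\item Set the copy blocks so that $\beta^\cp_\sigma=r_\sigma$, and extend this to a solution of the system in bits. Set the mask blocks so that the $\beta^\mk_\sigma$ are uniform in $\{0,\ldots,q-1\}$, independently of each other and of the previous choices.
\item Let $\ell_t$ be the largest multiple of $q_1q_2$ not exceeding $p_t-k-1$. Choose the $\alpha_t$ independently and uniformly in $\{0,\ldots,\ell_t-1\}$, conditioned on
\begin{equation}\label{e.cond}
\alpha^\mk_\sigma+i\,\beta^\mk_\sigma\equiv r_\sigma\pmod q\qquad\text{for all }\sigma=(i,q,s).
\end{equation}
Define $y(j)\in\Z_M$ by $y_t(j)=\alpha_t+j\beta_t$. These integers are at most $p_t-2$. By \eqref{e.cond}, $\rho_\sigma(j)=r_\sigma$ whenever $j\equiv i\pmod q$. So \eqref{e.pi} equals $o_j$, and all $2k+2$ sequences have second difference zero.
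\item Given $y$, choose the messages of the $2k+2$ tests independently by Z1. Encode them and pad with uniform bits, obtaining $o'\in\mathcal R'$. Then choose $(x'_j)_j$ by R2 for $\mathcal R'$ and $o'$.
\end{enumerate}

The result is a progression in $\prod_jX_j$ with the required images. It remains to bound the probabilities of its terms.

First consider $y(j)$. Before conditioning, the congruences \eqref{e.cond} are independent and each has probability exactly $1/q$. So, for $a\in\Z_M$ with residues $a_t$,
\[
\Pr\bigl(y(j)=a\mid\text{steps 1 and 2}\bigr)\le\prod_t\frac1{\ell_t}\prod_{\sigma=(i,q,s)}q\cdot\mathbf 1\bigl[a^\mk_\sigma+(i-j)\beta^\mk_\sigma\equiv r_\sigma\ (\mathrm{mod}\ q)\bigr].
\]
Average over the $\beta^\mk_\sigma$. If $j\not\equiv i\pmod q$, the factor of $\sigma$ has mean $1$. If $j\equiv i\pmod q$, the $F$ factors belonging to $(i,q)$ multiply to $q^F$ times the indicator that $R_{i,q}$ takes one particular value, determined by $a$.

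Now average over step 1. Each residue modulo $2^F$ occurs in $[0,q^F)$ between $\lfloor q^F/2^F\rfloor$ and $2\lfloor q^F/2^F\rfloor$ times. Hence $R_{i,q}$ takes each value with probability at most $2q^{-F}$. The pair $(R_{i,q_1},R_{i,q_2})$ takes each value with probability at most $2^{F+1}(q_1q_2)^{-F}$.

An index $i\ne j$ is congruent to $j$ modulo at most one of the two primes, so it contributes a factor of at most $2$. The index $i=j$ contributes at most $2^{F+1}$. Also $\ell_t\ge p_t-18k$, so $\prod_t\ell_t\ge M(1-18kF^{-4})^{F^3}\ge M/2$. Altogether,
\[
\Pr(y(j)=a)\le2^{k+1}\,2^F/M.
\]

Next condition on the whole of $y$. The string $o'_j$ is $2K_0^{2k+2}$-spread in $\{0,1\}^{F'}$. The event $x'_j=a'$ requires $o'_j=\pi'_j(a')$. So R2 for $\mathcal R'$ gives
\[
\Pr(x'_j=a'\mid y)\le2K_0^{2k+2}\,2^{-F'}\cdot K\,2^{F'}/M'.
\]
Multiplying the last two bounds proves R2 with constant $K_1K$, where $K_1=2^{k+2}K_0^{2k+2}$. This finishes the proof of Proposition~\ref{p.step}, and with it the proofs of Theorems~\ref{t.rep} and~\ref{t.main}.\qed

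\section{Conclusions and final comments}

We have shown that the removal lemma requires doubly exponential constants for one fixed, translation-invariant integer system in cyclic groups. For this system the version with $k$ different sets is provably much more costly than the version with one set.

We have not determined the true order of $\delta_k(\varepsilon)$, and there remains a large gap between Theorem~\ref{t.main} and the known upper bounds. The double exponential reflects the fact that Proposition~\ref{p.step} squares the size of the relation at a constant cost. A step that exponentiated the size at a constant cost would give a lower bound of tower type. Our argument does not give such a step, because each round in Section~\ref{s.zero} doubles the degree, and the degree is limited by $k$.

The constant $k_0$ is effective but very large, and we have made no attempt to reduce it. The proof says nothing about $k=3$, and in particular nothing about Green's lemma for one equation or about the Triangle Removal Lemma.

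\begin{thebibliography}{99}\small

\bibitem{Aar} J. Aaronson, A connection between matchings and removal in abelian groups, arXiv:1612.04172.

\bibitem{Beh} F. A. Behrend, On sets of integers which contain no three terms in arithmetical progression, \emph{Proc. Nat. Acad. Sci. U.S.A.} 32 (1946), 331--332.

\bibitem{BGW} M. Ben-Or, S. Goldwasser and A. Wigderson, Completeness theorems for non-cryptographic fault-tolerant distributed computation, \emph{Proc. STOC} (1988), 1--10.

\bibitem{CS} P. Candela and O. Sisask, A removal lemma for linear configurations in subsets of the circle, arXiv:1109.2939.

\bibitem{CFL} A. K. Chandra, M. L. Furst and R. J. Lipton, Multi-party protocols, \emph{Proc. STOC} (1983), 94--99.

\bibitem{CGKS} B. Chor, O. Goldreich, E. Kushilevitz and M. Sudan, Private information retrieval, \emph{J. ACM} 45 (1998), 965--981.

\bibitem{CF} D. Conlon and J. Fox, Graph removal lemmas, arXiv:1211.3487.

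\bibitem{EHPS} C. Elsholtz, Z. Hunter, L. Proske and L. Sauermann, Improving Behrend's construction: sets without arithmetic progressions in integers and over finite fields, preprint (2024).

\bibitem{Fox} J. Fox, A new proof of the graph removal lemma, \emph{Ann. of Math.} 174 (2011), 561--579.

\bibitem{FL} J. Fox and L. M. Lov\'asz, A tight bound for Green's arithmetic triangle removal lemma in vector spaces, arXiv:1606.01230.

\bibitem{FLS} J. Fox, L. M. Lov\'asz and L. Sauermann, A polynomial bound for the arithmetic $k$-cycle removal lemma in vector spaces, arXiv:1709.04440.

\bibitem{FR} P. Frankl and V. R\"odl, Extremal problems on set systems, \emph{Random Structures Algorithms} 20 (2002), 131--164.

\bibitem{Gow01} W. T. Gowers, A new proof of Szemer\'edi's theorem, \emph{Geom. Funct. Anal.} 11 (2001), 465--588.

\bibitem{Gow07} W. T. Gowers, Hypergraph regularity and the multidimensional Szemer\'edi theorem, \emph{Ann. of Math.} 166 (2007), 897--946.

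\bibitem{Green} B. Green, A Szemer\'edi-type regularity lemma in abelian groups, with applications, \emph{Geom. Funct. Anal.} 15 (2005), 340--376.

\bibitem{IKOS} Y. Ishai, E. Kushilevitz, R. Ostrovsky and A. Sahai, Zero-knowledge from secure multiparty computation, \emph{Proc. STOC} (2007), 21--30.

\bibitem{KSV12} D. Kr\'al', O. Serra and L. Vena, A removal lemma for systems of linear equations over finite fields, arXiv:0809.1846.

\bibitem{KSV13} D. Kr\'al', O. Serra and L. Vena, On the removal lemma for linear systems over abelian groups, arXiv:1106.4243.

\bibitem{LSS} J. Leng, A. Sah and M. Sawhney, Improved bounds for Szemer\'edi's theorem, arXiv:2402.17995.

\bibitem{NRS} B. Nagle, V. R\"odl and M. Schacht, The counting lemma for regular $k$-uniform hypergraphs, \emph{Random Structures Algorithms} 28 (2006), 113--179.

\bibitem{OAI} OpenAI, Quasipolynomial bounds for arithmetic progressions, preprint (2026), github.com/openai/math.

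\bibitem{Ran} R. A. Rankin, Sets of integers containing not more than a given number of terms in arithmetical progression, \emph{Proc. Roy. Soc. Edinburgh Sect. A} 65 (1960/61), 332--344.

\bibitem{RSk} V. R\"odl and J. Skokan, Regularity lemma for $k$-uniform hypergraphs, \emph{Random Structures Algorithms} 25 (2004), 1--42.

\bibitem{RS} I. Z. Ruzsa and E. Szemer\'edi, Triple systems with no six points carrying three triangles, \emph{Colloq. Math. Soc. J\'anos Bolyai} 18 (1978), 939--945.

\bibitem{Shamir} A. Shamir, How to share a secret, \emph{Comm. ACM} 22 (1979), 612--613.

\bibitem{Sha} A. Shapira, A proof of Green's conjecture regarding the removal properties of sets of linear equations, arXiv:0807.4901.

\bibitem{Spi} D. A. Spielman, Linear-time encodable and decodable error-correcting codes, \emph{IEEE Trans. Inform. Theory} 42 (1996), 1723--1731.

\bibitem{Var} P. Varnavides, On certain sets of positive density, \emph{J. London Math. Soc.} 34 (1959), 358--360.

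\bibitem{Vena} L. Vena, On the removal lemma for linear configurations in finite abelian groups, arXiv:1505.02280.

\end{thebibliography}

\end{document}
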